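\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}

\title[Brakke flows without unit density]{Brakke flows without unit density:\\ a center manifold in space-time}
\author{Claude}
\date{Autonomous unpublished manuscript}

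\begin{abstract}
Adapting the multiscale construction of the center manifold, we show that a Brakke flow of any multiplicity, dimension and codimension is covered in space-time, up to a null set, by countably many $C^\infty$ graphs. For integral flows we deduce that the defect in Brakke's inequality is a singular measure. An example shows that the null set cannot be taken closed, so that Brakke's almost everywhere regularity theorem fails without the unit density hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the regularity of $m$-dimensional Brakke flows $\{\mu_t\}_{t\in I}$ in an open set $U\subset\R^{m+n}$, where $m,n\geq1$ (see Definition~\ref{d:flow}). We write $d\mu=d\mu_t\,dt$ and $\cM=\supp\mu\subset U\times I$. A \emph{smooth graph} is a set which, in some orthonormal coordinates $(x,y)\in\R^m\times\R^n$, has the form $\{(x,f(x,t),t)\}$ with $f$ of class $C^\infty$ in all its variables. The theory rests on the following result of Brakke \cite{Bra}, for which we refer also to \cite{KT,Ton}.

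\begin{theorem}\label{t:brakke}
Assume that $\mu_t$ has multiplicity one for a.e.\ $t$. Then $\mu$-a.e.\ point has a space-time neighborhood in which $\cM$ is a smooth graph moving by mean curvature.
\end{theorem}

The unit density hypothesis is lost under limits and is not guaranteed by Brakke's existence theorem. The problem of what remains true without it goes back to \cite{Bra}; see also \cite{Ilm}. For static flows, i.e.\ stationary integral varifolds, it is now well understood. Menne \cite{Men} proved $C^2$ rectifiability, Brena, De Lellis and Franceschini \cite{BDF} proved $C^\infty$ rectifiability, and the recent preprint \cite{OA} shows that the singular set is null. Much less is known for flows which actually move. Menne's theorem applies to almost every time slice, but it does not relate different slices. In space-time, the best result known to us is due to Liu and Workman \cite{LW}: $\cM$ is parabolically rectifiable and has a static planar tangent flow at almost every point. This is a first order statement in the parabolic scaling, which yields no derivative in time.

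We obtain derivatives of all orders, in space and in time. Below, $\cB_r(p,t):=B_r(p)\times(t-r^2,t+r^2)$, and $O(r^\infty)$ stands for a quantity which is $O(r^N)$ as $r\downarrow0$ for every $N$.

\begin{theorem}\label{t:main}
For every Brakke flow there are countably many smooth graphs $\Sigma_i$ with the following property: $\mu$-a.e.\ point $X$ lies on some $\Sigma_i$ such that
\begin{itemize}
\item[(a)] $\sup_{\cM\cap\cB_r(X)}\dist(\cdot,\Sigma_i)=O(r^\infty)$;
\item[(b)] the difference between the normal velocity and the mean curvature vector of $\Sigma_i$ vanishes to infinite order at $X$.
\end{itemize}
\end{theorem}

A Brakke flow is defined by an inequality, and its failure to be an equality is recorded by a nonnegative measure $\nu$, see \eqref{e:defect}. This measure need not vanish, since a sheet may suddenly disappear. Our second result says that an integral flow cannot lose mass in a diffuse way.

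\begin{theorem}\label{t:defect}
If the flow is integral, then $\nu(\cB_r(X))=O(r^\infty)$ for $\mu$-a.e.\ $X$. In particular $\nu$ and $\mu$ are mutually singular. Moreover, at $\mu$-a.e.\ $X$ the generalized mean curvature is the normal velocity of the graph $\Sigma_i$ of Theorem~\ref{t:main}.
\end{theorem}

Finally, the conclusion of Theorem~\ref{t:brakke} is false in higher multiplicity, already for curves in the plane. Thus the theorem of \cite{OA} has no space-time analogue, and the covering in Theorem~\ref{t:main} cannot be upgraded to smoothness on an open set of full measure. To see this, choose $K$ of positive measure in the next statement.

\begin{theorem}\label{t:example}
Let $K\subset\R$ be a nonempty compact set with empty interior. There are $s>0$ and an integral Brakke flow in $U=\{|x_1|<s\}$, $I=\R$, with multiplicity at most $2$ and $\nu=0$, such that $\mu_t=2\,\cH^m\res\{y=0\}$ for $t\in K$ and $\cM$ is not an $(m+1)$-dimensional submanifold near any point of $\{y=0\}\times K$.
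\end{theorem}

The example is local, and we do not know whether there is one with compact support in $\R^{m+n}$. Note also that Theorem~\ref{t:main} does not claim that the $\Sigma_i$ solve the equation away from the contact points.

The proof follows the scheme which De Lellis and Spadaro \cite{DS} isolated from Almgren's construction of the center manifold. At each scale the surface is replaced by a solution of the linearized equation, manufactured from an \emph{average} of the surface. The nonlinear errors are superlinear, so that the Taylor polynomials at consecutive scales can be compared and summed well beyond the order of De Giorgi's excess decay. The local pieces are then glued. In order to reach every order we measure heights from the previous approximation rather than from a plane, as is done in \cite{Sav,BDF}.

What is new is the comparison between the flow and its average. In \cite{DS} and \cite{BDF} this goes through a Lipschitz approximation. Here we average against the heat kernel and apply Huisken's monotonicity formula with the two weights $2\pm w$, where $w$ is the normalized height. The two resulting inequalities squeeze $w$ against its caloric average, up to the oscillation of the Gaussian density. Neither multiple valued maps nor integrality are needed. Weighted monotonicity formulas come from Ecker's work \cite{Eck}, and they are used to prove $\eps$-regularity in multiplicity one in \cite{KT,DGS}.

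\section{Preliminaries}

\subsection{Notation and definitions}
Points of space-time are denoted by $X=(p,t)$. When coordinates $p=(x,y)\in\R^m\times\R^n$ are fixed, we write $z=(x,t)$ and set
\[
Z_r:=B^m_r\times(-r^2,r^2),\qquad \cC_r:=\{X: z\in Z_r,\ |y|<r\}.
\]
The symbols $\nabla$, $D$, $D^2$ involve only spatial derivatives, unless otherwise stated. An $m$-plane $T$ is identified with the orthogonal projection onto it, $\nabla^T:=T\nabla$, and matrices carry the Hilbert--Schmidt norm.

\begin{definition}\label{d:flow}
A family $\{\mu_t\}_{t\in I}$ of Radon measures on $U$, with $I$ an open interval, is a \emph{Brakke flow} if the following holds.
\begin{itemize}
\item[(i)] For a.e.\ $t$, $\mu_t=\theta_t\,\cH^m\res M_t$ with $M_t$ rectifiable and $\theta_t\geq1$. Moreover there is a vector field $H$, orthogonal a.e.\ to the approximate tangent plane $T$, such that
\begin{equation}\label{e:first}
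\int\dv_T\xi\,d\mu_t=-\int H\cdot\xi\,d\mu_t\qquad\text{for all }\xi\in C^1_c(U,\R^{m+n}).
\end{equation}
\item[(ii)] The mass of $\mu_t$ is locally bounded, locally uniformly in $t$, and $H\in L^2_{loc}(\mu)$.
\item[(iii)] For $t_1<t_2$ and $0\leq\phi\in C^1_c(U\times[t_1,t_2])$,
\begin{equation}\label{e:brakke}
\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\leq\int_{t_1}^{t_2}\!\!\int\big(\de_t\phi+\nabla\phi\cdot H-\phi|H|^2\big)\,d\mu_t\,dt .
\end{equation}
\end{itemize}
The flow is \emph{integral} if $\theta_t$ is integer valued for a.e.\ $t$. In this case the orthogonality in (i) is automatic \cite[5.8]{Bra}.
\end{definition}

By \eqref{e:brakke}, there is a nonnegative Radon measure $\nu$ such that
\begin{equation}\label{e:defect}
\int\phi\,d\nu=\int\big(\de_t\phi+\nabla\phi\cdot H-\phi|H|^2\big)\,d\mu\qquad\text{for all }\phi\in C^1_c(U\times I).
\end{equation}
We set $L\phi:=\de_t\phi-T:D^2\phi$, so that
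\begin{equation}\label{e:leibniz}
L(\phi\psi)=\phi\,L\psi+\psi\,L\phi-2\,\nabla^T\phi\cdot\nabla^T\psi .
\end{equation}
Multiplying by a cut-off, we can use test functions which are defined (and have the required sign) only near $\cM$, as long as their support meets $\cM$ in a compact set. This will be done without further comment.

The rescaled flows at the origin are $\mu^r_t(A):=r^{-m}\mu_{r^2t}(rA)$, with space-time measure $\mu^r$ and support $\cM^r$. Objects such as $T$ and $H$ always refer to the flow under consideration. Functions are rescaled by $f_r(x,t):=r^{-1}f(rx,r^2t)$.

\subsection{Huisken's monotonicity formula}
For $X=(p,t)$ let
\[
\rho_X(p',t'):=\big(4\pi(t-t')\big)^{-m/2}\exp\Big(-\frac{|p-p'|^2}{4(t-t')}\Big)\quad\text{if }t'<t,
\]
and $\rho_X:=0$ otherwise. The next statement is well known \cite{Hui,Whi,Eck}. Its proof is recalled in the appendix.

\begin{propos}\label{p:mono}
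There is a locally bounded, upper semicontinuous function $\Theta$ on $U\times I$, the Gaussian density, with the following properties.
\begin{itemize}
\item[(a)] $\int\phi\,\rho_X\,d\mu_s\to\Theta(X)\phi(X)$ as $s\uparrow t$, for every $\phi\in C_c(U\times I)$. Moreover, $\Theta\geq1$ on $\cM$.
\item[(b)] $\Theta(X)\,\phi(X)\leq\int\rho_X\,L\phi\,d\mu$ whenever $0\leq\phi\in C^2_c(U\times I)$.
\item[(c)] Locally uniformly in $X$ and for small $r$, we have $\mu_t(B_r(p))\leq Cr^m$ and, if $X\in\cM$, $\mu(\cB_r(X))\geq C^{-1}r^{m+2}$.
\end{itemize}
\end{propos}

\subsection{Typical points}
\begin{definition}\label{d:typical}
A point $X_0\in\cM$ is \emph{typical} if there is an $m$-plane $\pi$ such that, after translating $X_0$ to the origin and setting $Q:=\Theta(X_0)$, the following holds as $r\downarrow0$:
\begin{itemize}
\item[(T1)] $\mu^r\rightharpoonup Q\,(\cH^m\res\pi)\otimes dt$, and $\cM^r\to\pi\times\R$ locally in the Hausdorff distance;
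\item[(T2)] $\int_{\cB_R}\big(|T-\pi|+|\Theta-Q|+|H|^2\big)\,d\mu^r\to0$ for every $R>0$.
\end{itemize}
\end{definition}

When we say that \emph{the origin is typical}, it is understood that $\pi=\{y=0\}$.

\begin{propos}\label{p:typical}
$\mu$-almost every point is typical.
\end{propos}

Property (T1) corresponds to the result of \cite{LW} on tangent flows. To keep the paper self-contained, we prove Proposition~\ref{p:typical} in the appendix.

\subsection{Three technical lemmas}
For a smooth $\R^n$-valued function $f(x,t)$, let $T_f(z)$ be the tangent plane to the graph of $f(\cdot,t)$ at $(x,f(z))$. Let $(g^{ik}(Df))$ be the inverse of the matrix $(\delta_{ik}+\de_if\cdot\de_kf)$, and set
\[
\cR f:=\de_tf-g^{ik}(Df)\,\de_{ik}f .
\]
The normal velocity $V_f$ and the mean curvature vector $H_f$ of the graph satisfy
\begin{equation}\label{e:velocity}
V_f-H_f=T_f^\perp(0,\cR f).
\end{equation}

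\begin{lemma}\label{l:height}
Let $u(X):=y-f(z)$. At every point and for every $m$-plane $T$,
\[
|T-T_f|^2\leq2\,|\nabla^Tu|^2\qquad\text{and}\qquad|Lu|\leq|\cR f|+2\,|D^2f|\,|\nabla^Tu| .
\]
\end{lemma}

\begin{proof}
The rows of $A:=Du$ span $T_f^\perp$, and $AA^*=\mathrm{Id}+Df\,Df^*\geq\mathrm{Id}$. Hence $A^*A\geq T_f^\perp$ and
$|\nabla^Tu|^2=T:A^*A\geq T:T_f^\perp=\frac12|T-T_f|^2$.
The upper left $m\times m$ block of $T_f$ is $(g^{ik})$. Therefore $Lu=-\cR f+\sum_{i,k\leq m}(T-T_f)_{ik}\,\de_{ik}f$, which gives the second inequality.
\end{proof}

The \emph{weight} of the monomial $x^\alpha t^k$ is $|\alpha|+2k$. For $N\geq2$, let $\cS_N$ be the set of $\R^n$-valued polynomials $P(x,t)$ of weight at most $N$ such that the Taylor series of $\cR P$ at $0$ has no term of weight at most $N-2$. This set is closed and invariant under $P\mapsto P_r$. We denote by $\|P\|$ the largest modulus of a coefficient of $P$.

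\begin{lemma}\label{l:poly}
\begin{itemize}
\item[(a)] For every polynomial $q(x)$ of degree at most $N$ there is a unique $S(q)\in\cS_N$ with $S(q)(\cdot,0)=q$. The map $S$ is smooth, $S(0)=0$, and its differential at $0$ sends $q$ to the caloric polynomial with initial value $q$.
\item[(b)] If $P\in\cS_N$, $\|P\|\leq1$ and $r\leq1$, then $\sup_{Z_1}|\cR P_r|\leq C\,\|P\|^3\,r^N$, where $C=C(m,n,N)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $P=\sum P_{\alpha,k}\,x^\alpha t^k$. The Taylor coefficient of $x^\alpha t^k$ in $\cR P$ is $(k+1)P_{\alpha,k+1}$ plus a smooth function of the $P_{\beta,l}$ with $l\leq k$. Thus the conditions defining $\cS_N$ determine all the coefficients from the $P_{\alpha,0}$, smoothly and by recursion on $k$. Next,
\[
\cR P=(\de_t-\Delta)P-F,\qquad F:=\big(g^{ik}(DP)-\delta_{ik}\big)\de_{ik}P,
\]
and every space-time derivative of $F$ is bounded on $Z_1$ by $C\|P\|^3$ when $\|P\|\leq1$. This identifies the differential of $S$ at $0$. Since $(\de_t-\Delta)P$ has weight at most $N-2$, for $P\in\cS_N$ it is the Taylor polynomial of $F$ of that weight. Hence $|\cR P|\leq C\|P\|^3r^{N-1}$ on $Z_r$, and (b) follows from $(\cR P_r)(x,t)=r\,(\cR P)(rx,r^2t)$.
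\end{proof}

The last lemma performs the gluing. It belongs to a classical circle of ideas, see \cite{CZ,LT}. Here degrees, balls and derivatives are the ordinary ones of $\R^d$.

\begin{lemma}\label{l:glue}
Let $A\subset\R^d$ be compact and $v:A\to\R^n$. Assume that for every $N\geq1$ there are a constant $C_N$ and polynomials $P^N_z$, $z\in A$, of degree at most $N$, such that
\[
|v(z')-P^N_z(z')|\leq C_N|z'-z|^{N+1}\qquad\text{for all }z,z'\in A .
\]
Then there are $f_i\in C^\infty(\R^d,\R^n)$, $i\in\mathbb N$, with the following property: for a.e.\ $z\in A$ there is $i$ such that all the $P^N_z$ are Taylor polynomials of $f_i$ at $z$.
\end{lemma}

\begin{proof}
The compact sets $A_i:=\{z\in A: |A\cap B_r(z)|\geq\frac12|B_r|\text{ for all }r\leq1/i\}$ cover almost all of $A$. For $z\in A_i$, $r\leq1/i$ and $P$ of degree at most $N$ we have
\begin{equation}\label{e:remez}
|D^kP(z)|\leq C(d,n,N)\,r^{-k}\sup_{A\cap B_r(z)}|P| .
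\end{equation}
Indeed, after scaling this follows by compactness, because a nonzero polynomial vanishes only on a null set. Applying \eqref{e:remez} to $P^{N+1}_z-P^N_z$ and letting $r\downarrow0$, we see that the $P^N_z$ are the truncations of one formal series. Applying it to $P^N_z-P^N_{z'}$ with $z,z'\in A_i$ and $r=|z-z'|\leq1/i$, we get
\[
|D^k(P^N_z-P^N_{z'})(z)|\leq C|z-z'|^{N+1-k}\qquad\text{for }k\leq N.
\]
These are the hypotheses of Whitney's extension theorem for jets of infinite order \cite{Wh} on $A_i$, which provides $f_i$.
\end{proof}

\section{The approximating graphs and the main theorem}

The core of the paper is the following pointwise statement, whose proof occupies Sections~\ref{s:sup} and~\ref{s:proof}.

\begin{propos}\label{p:main}
If the origin is typical, there is a smooth function $f(x,t)$ with $f(0)=0$, $Df(0)=0$ and
\[
\sup_{\cM\cap\cC_r}|y-f(z)|+\sup_{Z_r}|\cR f|=O(r^\infty).
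\]
\end{propos}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For a typical point $X$, let $\Sigma_X$ be the graph given by Proposition~\ref{p:main}. By \eqref{e:velocity}, it satisfies (a) and (b) at $X$. Every $m$-plane projects isomorphically onto some coordinate $m$-plane. It is therefore enough to fix coordinates $(x,y)$ and a compact set $W\subset U\times I$, and to cover almost all of the set $E$ of typical points in $W$ whose plane $\pi$ projects isomorphically onto $\{y=0\}$.

Let $X\in E$. By the implicit function theorem, $\Sigma_X$ is near $X$ the graph of a smooth function $f_X$ in the fixed coordinates. The Euclidean ball of radius $r^2\leq1$ centered at $X$ is contained in $\cB_r(X)$, and hence
\begin{equation}\label{e:contact}
|y'-f_X(z')|=O(|X'-X|^\infty)\qquad\text{for }X'\in\cM .
\end{equation}
For $N,\Lambda\geq1$, let $F_{N,\Lambda}$ be the set of $X\in\cM\cap W$ for which there is a polynomial $P$ in the variable $z'-z$, of ordinary degree at most $N$ and with coefficients bounded by $\Lambda$, such that
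\begin{equation}\label{e:uniform}
|y'-P(z')|\leq\Lambda\,|X'-X|^{N+1}\qquad\text{for all }X'\in\cM\text{ with }|X'-X|<1/\Lambda .
\end{equation}
These sets are compact and increase with $\Lambda$, and $E\subset F:=\bigcap_N\bigcup_\Lambda F_{N,\Lambda}$ by \eqref{e:contact}. Given $\eps>0$, choose $\Lambda_N$ with $\mu(F\setminus F_{N,\Lambda_N})<2^{-N}\eps$, and set $G:=\bigcap_NF_{N,\Lambda_N}$. Then $\mu(F\setminus G)<\eps$, so it suffices to cover almost all of $E\cap G$.

By \eqref{e:uniform} with $N=1$, we have $|y'-y|\leq C\Lambda_1|z'-z|$ for $X,X'\in G$ with $|X'-X|\leq1/(2\Lambda_1)$. Thus $G$ is a finite union of graphs of Lipschitz functions $v:A\to\R^n$, with $A\subset\R^{m+1}$ compact. By \eqref{e:uniform} and the bounds on the coefficients, each such $v$ satisfies the assumptions of Lemma~\ref{l:glue}. Let $f_i$ be the resulting functions and $\Sigma_i$ their graphs.

The portion of the graph of $v$ over a translate of $Z_r$, $r\leq 1$, lies in a parabolic ball of radius $Cr$. By Proposition~\ref{p:mono}(c), its $\mu$-measure is at most $Cr^{m+2}$. So Lebesgue null subsets of $A$ lift to $\mu$-null sets. Consequently, for $\mu$-a.e.\ $X\in E$ on the graph of $v$, the point $z$ is a density point of $A$ and there is $i$ with $|v(z')-f_i(z')|=O(|z'-z|^\infty)$ on $A$. By \eqref{e:contact} the same holds with $f_X$ in place of $f_i$. Then \eqref{e:remez} shows that $f_i$ and $f_X$ have the same Taylor series at $z$. Hence $X\in\Sigma_i$, and $\Sigma_i$ inherits (a) and (b) from $\Sigma_X$.
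\end{proof}

\section{$L^\infty$-estimate}\label{s:sup}

In this section the origin is typical, $r_j\downarrow0$, and we abbreviate $\mu^j:=\mu^{r_j}$, $\cM^j:=\cM^{r_j}$. The symbol $o(1)$ refers to $j\to\infty$ and is always uniform with respect to the point. By (T1), $|y|=o(1)$ on $\cM^j\cap\cC_1$.

We first describe the averages. Let $\Gamma$ be the heat kernel of $\R^m$, extended by $0$ to $t\leq0$. Given $s\in(0,1]$, fix $\chi\in C^\infty_c(Z_s)$ with $0\leq\chi\leq1$ and $\chi=1$ on $Z_{3s/4}$. For $z\in Z_{s/2}$ define
\[
k^s_z(z'):=\Gamma(z-z')\,(\de_t\chi+\Delta\chi)(z')+2\,\nabla_{x'}\big[\Gamma(z-z')\big]\cdot\nabla\chi(z').
\]
This kernel vanishes for $z'\in Z_{3s/4}$. Hence it is smooth in $(z,z')$, with bounded derivatives, and it is caloric in $z$. Since $(\de_{t'}+\Delta_{x'})\big(\chi\,\Gamma(z-\cdot)\big)=k^s_z-\delta_z$, we also have $\int k^s_z\,dz'=1$.

\begin{lemma}\label{l:mean}
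Let $\psi_j$ be smooth functions on $\cC_s$ which are nonnegative near $\cM^j\cap\cC_s$. Assume that $\psi_j\leq C$ and $L\psi_j\leq o(1)$ hold $\mu^j$-a.e.\ in $\cC_s$. Then
\begin{equation}\label{e:mean}
\Theta(X)\,\psi_j(X)\leq\int_{\cC_s}\psi_j\,k^s_z\,d\mu^j+o(1)\qquad\text{for all }X\in\cM^j\cap\cC_{s/2}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index from $\psi_j$, write $\rho=\rho_X$ and restrict all integrals to $\cC_s$. Regard $\chi$ as a function independent of $y$. The vector field $\psi\rho\nabla\chi$ is smooth, because $\nabla\chi$ vanishes near $X$. Inserting it in \eqref{e:first} we find
\[
-\int\rho\,\nabla^T\psi\cdot\nabla\chi\,d\mu^j=\int\psi\,\big(\nabla^T\rho\cdot\nabla\chi+\rho\,T:D^2\chi+\rho\,H\cdot\nabla\chi\big)\,d\mu^j .
\]
Combine this with \eqref{e:leibniz} and Proposition~\ref{p:mono}(b) for $\phi=\chi\psi$. The result is
\[
\Theta(X)\psi(X)\leq\int\chi\rho\,L\psi\,d\mu^j+\int\psi\,K_X\,d\mu^j,
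\]
where
\[
K_X:=\rho\,\big(\de_t\chi+T:D^2\chi+2H\cdot\nabla\chi\big)+2\,\nabla^T\rho\cdot\nabla\chi .
\]
By Proposition~\ref{p:mono}(c), $\int\chi\rho\,d\mu^j\leq C$, so the first integral is at most $o(1)$. On the support of the derivatives of $\chi$, the function $\rho_X(X')$ has bounded derivatives in $(X,X')$, and it equals $\Gamma(z-z')$ when $y=y'=0$. Therefore
\[
|K_X(X')-k^s_z(z')|\leq C\big(|T(X')-\pi|+|H(X')|+|y|+|y'|\big).
\]
By (T1) and (T2), the integral of the right hand side with respect to $\mu^j$ is $o(1)$.
\end{proof}

We can now show that, over any almost flat and almost exact solution, all the sheets of the flow collapse onto a single caloric function.

\begin{propos}\label{p:caloric}
Let $\eps_j>0$ tend to $0$ and let $f_j\in C^\infty(Z_1,\R^n)$ satisfy
\[
\sup_{\cM^j\cap\cC_1}|y-f_j|\leq\eps_j\qquad\text{and}\qquad\sup_{Z_1}\Big(|Df_j|+|D^2f_j|+\frac{|\cR f_j|}{\eps_j}\Big)\to0 .
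\]
Then there is a caloric function $h:Z_{1/2}\to\R^n$, with $|h|\leq C(m)$, such that along a subsequence
\[
\sup_{\cM^j\cap\cC_{1/8}}|y-f_j-\eps_jh|=o(\eps_j).
\]
\end{propos}

\begin{proof}
Set $w_j:=(y-f_j)/\eps_j$, so that $|w_j|\leq1$ on $\cM^j\cap\cC_1$. By Lemma~\ref{l:height}, there are $\delta_j\in(0,\frac12]$ tending to $0$ such that, for large $j$,
\begin{equation}\label{e:Lw}
|Lw_j|\leq\delta_j\big(1+2|\nabla^Tw_j|\big).
\end{equation}
By (T1), along a subsequence $w_j\,\mu^j\rightharpoonup Q\,\bar w(z)\,dz$ in $\cC_1$, where $dz$ is the Lebesgue measure on $\{y=0\}$ and $|\bar w|\leq1$. We define
\[
h(z):=\int k^1_z(z')\,\bar w(z')\,dz'\qquad\text{for }z\in Z_{1/2}.
\]
This function is caloric and $|h|\leq C(m)$.

Let $e$ be a coordinate vector of $\R^n$ or its opposite, and let $\psi_j:=2+e\cdot w_j+\delta_j|w_j|^2$. On $\cM^j\cap\cC_1$ we have $1\leq\psi_j\leq4$. Moreover, by \eqref{e:leibniz} and \eqref{e:Lw},
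\[
L\psi_j=(e+2\delta_jw_j)\cdot Lw_j-2\delta_j|\nabla^Tw_j|^2\leq2\delta_j\big(1+2|\nabla^Tw_j|-|\nabla^Tw_j|^2\big)\leq4\delta_j .
\]
We apply Lemma~\ref{l:mean} with $s=1$. The kernels $k^1_z$ form an equicontinuous family with a common compact support, so the integrals in \eqref{e:mean} converge uniformly in $z$. Thus
\[
\Theta(X)\,\big(2+e\cdot w_j(X)\big)\leq Q\,\big(2+e\cdot h(z)\big)+o(1)\qquad\text{on }\cM^j\cap\cC_{1/2},
\]
and hence $Q\,e\cdot(w_j-h)\leq3\,|\Theta-Q|+o(1)$. Since both signs of $e$ are allowed and $Q\geq1$,
\begin{equation}\label{e:squeeze}
|w_j-h|\leq C\,|\Theta-Q|+o(1)\qquad\text{on }\cM^j\cap\cC_{1/2}.
\end{equation}
The left hand side is bounded. By (T2) we infer
\begin{equation}\label{e:L2}
\int_{\cC_{1/2}}|w_j-h|^2\,d\mu^j\to0 .
\end{equation}

It remains to treat the points whose density is far from $Q$. Let $\tilde f_j:=f_j+\eps_jh$. On $Z_{1/4}$ we have $|D\tilde f_j|+|D^2\tilde f_j|=o(1)$ and, since $h$ is caloric,
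\[
\cR\tilde f_j=\cR f_j+\eps_j\big(\delta_{ik}-g^{ik}(D\tilde f_j)\big)\de_{ik}h-\big(g^{ik}(D\tilde f_j)-g^{ik}(Df_j)\big)\de_{ik}f_j=o(\eps_j).
\]
So \eqref{e:Lw} holds in $\cC_{1/4}$ also for $\tilde w_j:=(y-\tilde f_j)/\eps_j=w_j-h$, with a different infinitesimal sequence $\tilde\delta_j$. On $\cM^j\cap\cC_{1/4}$ it follows that
\[
L|\tilde w_j|^2\leq C\tilde\delta_j\big(1+2|\nabla^T\tilde w_j|\big)-2|\nabla^T\tilde w_j|^2\leq o(1).
\]
Lemma~\ref{l:mean} with $s=\frac14$, together with \eqref{e:L2}, gives $\Theta\,|\tilde w_j|^2\leq o(1)$ on $\cM^j\cap\cC_{1/8}$. As $\Theta\geq1$ on $\cM^j$, the proof is complete.
\end{proof}

\section{Proof of Proposition~\ref{p:main}}\label{s:proof}

We keep assuming that the origin is typical. The first step compares the approximations at two consecutive scales.

\begin{lemma}\label{l:step}
For every $N\geq2$ there are $\sigma\in(0,\frac18]$ and $C_0,\delta>0$ with the following property. Assume that $0<r,\eps\leq\delta$ and that $P\in\cS_N$ satisfies
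\[
\|P\|\leq\delta,\qquad\sup_{Z_1}|\cR P|\leq\delta\eps,\qquad\sup_{\cM^r\cap\cC_1}|y-P|\leq\eps .
\]
Then there is $P'\in\cS_N$ such that
\[
\|P'-P\|\leq C_0\,\eps\qquad\text{and}\qquad\sup_{\cM^r\cap\cC_\sigma}|y-P'|\leq\sigma^{N+1/2}\eps .
\]
\end{lemma}

\begin{proof}
Let $h$ be caloric in $Z_{1/2}$ and bounded by the constant $C(m)$ of Proposition~\ref{p:caloric}. Its Taylor polynomial $\bar h$ of weight $N$ at $0$ is caloric. By the interior estimates, there is $C_1=C_1(m,n,N)$ such that $\|\bar h\|\leq C_1$ and $|h-\bar h|\leq C_1\sigma^{N+1}$ on $Z_\sigma$ for all $\sigma\leq\frac18$. We fix $C_0:=2C_1$ and $\sigma$ with $2C_1\sigma^{1/2}\leq1$.

If no $\delta$ works, we find counterexamples $r_j,\eps_j,P_j$ corresponding to $\delta=1/j$. Proposition~\ref{p:caloric} applies to $f_j=P_j$ and yields a subsequence and a function $h$. Set
\[
P_j':=S\big(P_j(\cdot,0)+\eps_j\bar h(\cdot,0)\big)\in\cS_N .
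\]
Since $P_j\to0$, Lemma~\ref{l:poly}(a) gives $\|P'_j-P_j-\eps_j\bar h\|=o(\eps_j)$. Hence $\|P'_j-P_j\|\leq(C_1+o(1))\eps_j$ and $|y-P_j'|\leq(C_1\sigma^{N+1}+o(1))\eps_j$ on $\cM^{r_j}\cap\cC_\sigma$. For large $j$ this is a contradiction.
\end{proof}

Next we iterate. The point is that the error in Lemma~\ref{l:poly}(b) is superlinear.

\begin{lemma}\label{l:iterate}
For every $N\geq2$ there is $P_N\in\cS_N$ with $\sup_{\cM\cap\cC_r}|y-P_N|=O(r^{N+1/2})$.
\end{lemma}

\begin{proof}
Let $\eps_0\leq\delta$ be a small number, to be specified below. By (T1) there is $r_0\leq\delta$ such that $|y|\leq\eps_0$ on $\cM^{r_0}\cap\cC_1$. Replacing the flow by $\{\mu^{r_0}_t\}$, we may assume that this holds for $\cM$ itself and that Lemma~\ref{l:step} is available for all $r\leq1$.

Set $s_k:=\sigma^k$ and $P^0:=0$. We construct inductively $P^k\in\cS_N$ such that
\begin{gather}
\sup_{\cM\cap\cC_{s_k}}|y-P^k|\leq\eps_0\,s_k^{N+1/2},\label{e:ind1}\\
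\big|(P^{k}-P^{k-1})_{\alpha,l}\big|\leq C_0\,\eps_0\,s_{k-1}^{N+1/2-|\alpha|-2l}\qquad(k\geq1).\label{e:ind2}
\end{gather}
Suppose this has been done up to $k$. The exponents in \eqref{e:ind2} are at least $\frac12$, so $\|P^k\|\leq C\eps_0$ with $C$ independent of $k$ and $\eps_0$. Consider $P:=(P^k)_{s_k}$ and $\eps:=\eps_0s_k^{N-1/2}$. By \eqref{e:ind1}, $|y-P|\leq\eps$ on $\cM^{s_k}\cap\cC_1$. In particular $|P(0)|\leq\eps$, because $0\in\cM$. The other coefficients do not increase under the rescaling, and thus $\|P\|\leq C\eps_0$. Finally, by Lemma~\ref{l:poly}(b),
\[
\sup_{Z_1}|\cR P|\leq C\eps_0^3s_k^N\leq C\eps_0^2\,\eps .
\]
If $\eps_0$ is small enough, independently of $k$, Lemma~\ref{l:step} applies with $r=s_k$. The polynomial $P^{k+1}:=(P')_{1/s_k}$ then satisfies \eqref{e:ind1} and \eqref{e:ind2}.

By \eqref{e:ind2}, the $P^k$ converge to some $P_N\in\cS_N$ and $|P_N-P^k|\leq Cs_k^{N+1/2}$ on $Z_{s_k}$. Together with \eqref{e:ind1}, this proves the lemma.
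\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
We claim that a polynomial $P(z)$ with $\sup_{\cM\cap\cC_r}|P|=o(r^N)$ has no term of weight at most $N$. Otherwise, let $\bar P\neq0$ be its part of lowest weight $l\leq N$. Then $r^{-l}P(rx,r^2t)\to\bar P$ uniformly on $Z_1$. By (T1), the projections of $\cM^r\cap\cC_1$ become dense in $Z_1$, which forces $\bar P=0$.

By the claim, $P_{N+1}-P_N$ contains only terms of weight $N+1$. Moreover $P_N$ has no term of weight $0$ or $1$, since $|y|=o(r)$ on $\cM\cap\cC_r$. By Borel's lemma there is a smooth $f$ whose Taylor polynomial of weight $N$ is $P_N$, for every $N$. On $Z_r$ we have $f-P_N=O(r^{N+1})$, $\cR f-\cR P_N=O(r^{N-1})$ and $\cR P_N=O(r^{N-1})$. Since $N$ is arbitrary, $f$ has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{t:defect}}

Integrality is essential here, as shown by a static plane with multiplicity $1+e^{-t}$. It enters through the following variant of Allard's strong constancy lemma \cite{All}. In its statement balls are taken in $\R^m$.

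\begin{lemma}\label{l:constancy}
Let $q\in L^1(B_3)$ be integer valued. Assume that $|\int q\,\de_i\phi|\leq e\,\|\phi\|_{C^1}$ for all $\phi\in C^1_c(B_3)$ and all $i$. Then there is an integer $k$ such that
\[
\Big|\int(q-k)\,\phi\Big|\leq C(m)\,e\,\|\phi\|_{C^1}\qquad\text{for all }\phi\in C^1_c(B_2).
\]
\end{lemma}

\begin{proof}
Fix $\varphi\in C^\infty_c(B_1)$ with $\varphi\geq0$ and $\int\varphi=1$, and let $c:=\int q\varphi$. The hypothesis gives $|\int q\,(\phi-\phi(\cdot-a))|\leq Ce|a|\|\phi\|_{C^1}$, provided the intermediate translates of $\phi$ are supported in $B_3$. Both $\phi-\phi*\varphi$ and $(\int\phi)\varphi-\phi*\varphi$ are superpositions of such differences. Hence
\begin{equation}\label{e:const}
\Big|\int(q-c)\,\phi\Big|\leq Ce\|\phi\|_{C^1}\qquad\text{for all }\phi\in C^1_c(B_2),
\end{equation}
and we only need to show that $\dist(c,\mathbb Z)\leq Ce$.

Let $\zeta\in C^\infty_c(B_2)$ be equal to $1$ on $B_1$, and set $v:=\zeta(q-c)$. By the hypothesis and \eqref{e:const}, $|\int v\,\de_i\phi|\leq Ce\|\phi\|_{C^1(\bar B_2)}$ for every $\phi\in C^1(\R^m)$. By the Hahn--Banach theorem, $\de_iv=\sum_l\de_lA_{il}+b_i$, where $A_{il}$ and $b_i$ are measures on $\bar B_2$ of mass at most $Ce$. Denote mollification by a superscript $s$ and the fundamental solution of the Laplacian by $E$. Then
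\[
v^s=\sum_{i,l}\de_{il}E*A^s_{il}+\sum_i\de_iE*b^s_i .
\]
The second sum has norm at most $Ce$ in $L^1(B_1)$. The first one obeys the weak $(1,1)$ estimate for singular integrals \cite[Chapter II]{St}. Letting $s\downarrow0$, we obtain $|\{|q-c|>\lambda\}\cap B_1|\leq Ce/\lambda$ for every $\lambda>0$. So $|q-c|\leq Ce$ on a set of positive measure, and $q$ is integer valued.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:defect}]
Assume that the origin is typical and let $f$ be as in Proposition~\ref{p:main}. We regard $T_f$ and $H_f$ as functions independent of $y$. We will show that
\begin{equation}\label{e:goal}
\nu(\cC_r)+\int_{\cC_r}|H-H_f|^2\,d\mu=O(r^\infty).
\end{equation}
This implies the theorem. Indeed, by Propositions~\ref{p:typical} and~\ref{p:mono}(c), the density of $\nu$ with respect to $\mu$ then vanishes $\mu$-a.e. Moreover, if the origin is a Lebesgue point of $H$, then $H(0)=H_f(0)=V_f(0)$. We saw in the proof of Theorem~\ref{t:main} that $\Sigma_i$ has the same Taylor series as the graph of $f$.

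Powers of $r$ are irrelevant in \eqref{e:goal}. We therefore pass to the rescaled flow and write $\mu,\nu,f$ for $\mu^r,\nu^r,f_r$. All integrals are restricted to $\cC_4$. Now $f\to0$ in $C^\infty(Z_4)$ as $r\downarrow0$, while $u:=y-f$ is $O(r^\infty)$ on $\cM\cap\cC_4$ and $\cR f=O(r^\infty)$ on $Z_4$.

\smallskip
\emph{Step 1: the tilt.} By \eqref{e:first} and \eqref{e:defect}, $\int L\phi\,d\mu\geq0$ for $0\leq\phi\in C^2_c$. Choose $\phi=\chi|u|^2$, where $0\leq\chi\in C^\infty_c(Z_4)$ equals $1$ on $Z_3$. Since $L\phi\leq-2\chi|\nabla^Tu|^2+C|u|$ on $\cM\cap\cC_4$, Lemma~\ref{l:height} shows that $\tau:=|T-T_f|$ satisfies $\int_{\cC_3}\tau^2\,d\mu=O(r^\infty)$. By (T2) and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:e}
e(t):=\int_{\{|x|<3\}}(1+|H|)\,\tau\,d\mu_t\qquad\text{satisfies}\qquad\int_{-4}^4e(t)\,dt=O(r^\infty).
\end{equation}

\smallskip
\emph{Step 2: the mass.} Let $J(T)$ be the Jacobian of the projection of $T$ onto $\pi$, and let $J_f:=J(T_f)$. The area element of the graph of $f$ is $J_f^{-1}dx$. The function $J$ is bounded, and it is smooth near $\pi$, so $|J(T)-J_f|\leq C\tau$. For a.e.\ $t\in(-4,4)$, the area formula provides an integer valued $q_t\in L^1(B_3)$ with
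\[
\int\phi(x)\,J(T)\,d\mu_t=\int\phi\,q_t\,dx\qquad\text{for all }\phi\in C_c(B_3).
\]
Given $\phi\in C^1_c(B_3)$, consider the field $\xi:=\phi\,J_f\,(e_i,\de_if)$. It takes values in $T_f$, and $\dv_{T_f}\xi=J_f\,\de_i\phi$. Since $H\perp T$, we get
\[
|\dv_T\xi-J(T)\,\de_i\phi|\leq C\tau\|\phi\|_{C^1}\qquad\text{and}\qquad|H\cdot\xi|\leq C\tau|H|\,|\phi| .
\]
By \eqref{e:first}, $|\int q_t\,\de_i\phi|\leq Ce(t)\|\phi\|_{C^1}$. Lemma~\ref{l:constancy} then yields an integer $k(t)$ such that
\begin{equation}\label{e:mass}
\Big|\int\phi\,d\mu_t-k(t)\int\phi\,J_f^{-1}\,dx\Big|\leq Ce(t)\,\|\phi\|_{C^1}\qquad\text{for all }\phi\in C^1_c(B_2).
\end{equation}

To identify $k(t)$, let $\varphi$ be as in the previous proof and let $0\leq\eta\in C^\infty_c(B^n_4)$ be equal to $1$ on $B^n_1$. Set $a(t):=\int\varphi(x)\eta(y)\,d\mu_t$. By \eqref{e:brakke} and (T2), $a(t_2)\leq a(t_1)+o(1)$ for $-6<t_1<t_2<6$, as $r\downarrow0$. By (T1), the averages of $a$ over $(-6,-5)$ and $(5,6)$ tend to $Q$. Hence $a(t)=Q+o(1)$ uniformly for $|t|\leq4$, and \eqref{e:mass} gives
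\[
|k(t)-Q|\leq o(1)+Ce(t).
\]
In view of \eqref{e:e}, $Q$ is an integer. It follows that $|k(t)-Q|\leq2Ce(t)$ for small $r$. Thus \eqref{e:mass} holds with $Q$ in place of $k(t)$.

\smallskip
\emph{Step 3: conclusion.} Let now $0\leq\chi\in C^\infty_c(Z_2)$ be equal to $1$ on $Z_1$, and set $\xi:=\nabla\chi-2\chi H_f$. By \eqref{e:defect} and \eqref{e:first},
\[
\int\chi\,d\nu+\int\chi\,|H-H_f|^2\,d\mu=\int\big(\de_t\chi-\dv_T\xi+\chi|H_f|^2\big)\,d\mu .
\]
By Step 1 we can replace $T$ by $T_f$ on the right, at the price of an error $O(r^\infty)$. The integrand is then a smooth function of $z$ with bounded derivatives. By Step 2 we can replace $d\mu$ by $Q\,J_f^{-1}dz$ at the same price. After an integration by parts on the graph of $f$, we are left with
\[
Q\int\big(\de_t\chi+\nabla\chi\cdot H_f-\chi|H_f|^2\big)\,J_f^{-1}\,dz .
\]
On the other hand, the first variation formula for the moving graph reads
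\[
\int\big(\de_t\chi+\nabla\chi\cdot V_f-\chi\,H_f\cdot V_f\big)\,J_f^{-1}\,dz=0 .
\]
Since $V_f-H_f=O(r^\infty)$ by \eqref{e:velocity}, we conclude \eqref{e:goal}.
\end{proof}

\section{Proof of Theorem~\ref{t:example}}

We solve the curve shortening equation sideways, with Gevrey data. This device goes back to Tychonoff's example for the heat equation and is familiar in control theory \cite{Jon,GL}. Since we need it for a quasilinear equation, we give the argument. In this section $x$ is a real variable.

Let $\gamma(\tau):=e^{-1/\tau}$ for $\tau>0$ and $\gamma(\infty):=1$. By Cauchy's estimates, $|\gamma^{(j)}|\leq C^j(j!)^2$. Define $\omega:=0$ on $K$ and $\omega(t):=\gamma(t-a)\,\gamma(b-t)$ on each component $(a,b)$ of $\R\setminus K$. On $\R\setminus K$ we have $\omega>0$ and $|\omega^{(j)}|\leq(2C)^j(j!)^2$, and all derivatives tend to $0$ at the finite endpoints of the components. Hence $\omega$ is smooth on $\R$ and vanishes to infinite order on $K$.

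We look for a solution $f=\sum_kf_k(t)\,x^k$ of
\begin{equation}\label{e:csf}
f_{xx}=(1+f_x^2)\,f_t
\end{equation}
with $f_0=\omega$ and $f_1=0$. The coefficients are determined by
\begin{equation}\label{e:rec}
(k+1)(k+2)\,f_{k+2}=f_k'+\sum_{a+b+c=k}(a+1)(b+1)\,f_{a+1}\,f_{b+1}\,f_c' .
\end{equation}
In particular each $f_k$ vanishes to infinite order on $K$. To prove convergence, associate to a function $v(t)$ with bounded derivatives the formal series
\[
\hat v(\zeta):=\sum_j\frac{\|v^{(j)}\|_\infty}{(2j)!}\,\zeta^{2j},
\]
and write $\ll$ for coefficientwise inequality. Then $\widehat{v'}=\de_\zeta^2\hat v$ and $\widehat{vw}\ll\hat v\,\hat w$, the latter because $\binom ji\leq\binom{2j}{2i}$. The series $\hat\omega$ converges near $0$. By the Cauchy--Kovalevskaya theorem, the problem
\[
F_{xx}=(1+F_x^2)\,F_{\zeta\zeta},\qquad F(0,\zeta)=\hat\omega(\zeta),\qquad F_x(0,\zeta)=0
\]
has an analytic solution $F=\sum_kF_k(\zeta)\,x^k$ near the origin. The $F_k$ obey \eqref{e:rec} with $\de_\zeta^2$ in place of the time derivative. By induction, $\hat f_k\ll F_k$. Therefore $\|f_k^{(j)}\|_\infty\leq C\,(2j)!\,s^{-k-2j}$ for some $s>0$, and $f$ is a smooth solution of \eqref{e:csf} on $(-s,s)\times\R$.

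For $t\in K$ we have $f(\cdot,t)\equiv0$. For $t\notin K$ the function $f(\cdot,t)$ is analytic and $f(0,t)>0$, so its zeros are isolated. In $U=\{|x_1|<s\}\subset\R^{m+n}$ we set
\[
\mu_t:=\cH^m\res\{y=0\}+\cH^m\res\big\{y=(f(x_1,t),0,\ldots,0)\big\}.
\]
Both sheets move smoothly by mean curvature. At each time they either coincide or meet in an $\cH^m$-null set. Hence $\{\mu_t\}$ is an integral Brakke flow with multiplicity at most $2$ and $\nu=0$.

Let $X\in\{y=0\}\times K$. If $\cM$ were an $(m+1)$-dimensional submanifold near $X$, it would locally coincide with $\{y=0\}\times\R$, which it contains. But $K$ has empty interior, so every neighborhood of $X$ contains points of the second sheet with $y\neq0$. This contradiction proves the theorem.\qed

\appendix
\section{Monotonicity and tangent planes}

\begin{proof}[Proof of Proposition~\ref{p:mono}]
Let $0\leq\phi\in C^2_c(U\times I)$, $\rho=\rho_X$ and $s_1<s_2<t$. Test \eqref{e:brakke} with $\phi\rho$ and add \eqref{e:first} for $\xi=\phi\nabla\rho-\rho\nabla\phi$. We use $H\perp T$ and the identity $\de_t\rho+T:D^2\rho+|T^\perp\nabla\rho|^2/\rho=0$. The integrand becomes $\rho\,L\phi-\phi\rho\,|H-T^\perp\nabla\rho/\rho|^2$, whence
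\begin{equation}\label{e:huisken}
\int\phi\rho\,d\mu_{s_2}-\int\phi\rho\,d\mu_{s_1}\leq\int_{s_1}^{s_2}\!\!\int\rho\,L\phi\,d\mu_s\,ds .
\end{equation}

Let $X$ range in a compact set, and fix a cut-off $\chi$ equal to $1$ in a neighborhood of it. Then $\rho_XL\chi$ is uniformly bounded. So, for $G(X,s):=\int\chi\rho_X\,d\mu_s$, the function $G(X,s)+C(t-s)$ is nonincreasing in $s<t$. Consequently $G\leq C$, and $\Theta(X):=\lim_{s\uparrow t}G(X,s)$ exists and is upper semicontinuous. The bound $G((p,t+r^2),t)\leq C$ gives the first estimate in (c). Comparing $\rho_X$ with the kernel centered at $(p,2t-s)$, we also get, for $t-s$ small,
\begin{equation}\label{e:tail}
\int_{\{|p'-p|\geq R\sqrt{t-s}\}}\chi\rho_X\,d\mu_s\leq Ce^{-R^2/8}.
\end{equation}
This yields the limit in (a), and (b) follows from \eqref{e:huisken}.

Suppose that $\mu_t$ has an approximate tangent plane with multiplicity at least $1$ at $p$. For $s<t$,
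\[
1\leq\liminf_{\tau\downarrow0}G((p,t+\tau),t)\leq G((p,t),s)+C(t-s),
\]
and thus $\Theta(p,t)\geq1$. Such points are dense in $\cM$, so $\Theta\geq1$ on $\cM$. Finally, for $X\in\cM$ apply (b) to a standard cut-off $\phi$ supported in $\cB_r(X)$ and equal to $1$ on $\cB_{r/2}(X)$. Since $|\rho_XL\phi|\leq Cr^{-m-2}$, we obtain the second estimate in (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:typical}]
By Proposition~\ref{p:mono}(c), $\mu$ is locally doubling on $\cM$ with respect to the parabolic balls. Hence $\mu$-a.e.\ $X_0$ is a Lebesgue point of $T$, $\Theta$ and $|H|^2$, and satisfies $\nu(\cB_r(X_0))=O(r^{m+2})$. Take such a point as the origin, with $\pi:=T(0)=\{y=0\}$. Then (T2) holds and, more precisely, by scaling
\[
\nu^r(\cB_R)+\int_{\cB_R}|H|^2\,d\mu^r=O(r^2)\qquad\text{for every }R>0.
\]

Let $\bar\mu$ be the weak limit of a sequence $\mu^{r_j}$ with $r_j\downarrow0$. Passing to the limit in \eqref{e:first} and \eqref{e:defect}, we find $\int\dv_\pi\xi\,d\bar\mu=0$ and $\int\de_t\phi\,d\bar\mu=0$ for all test functions. So $\bar\mu=dx\otimes\lambda\otimes dt$ for some measure $\lambda$ on $\R^n$. By Proposition~\ref{p:mono}(a) and \eqref{e:tail},
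\[
\int_{\{-b<t<-a\}}\rho_0\,d\bar\mu=(b-a)\,Q\qquad\text{for all }0<a<b .
\]
This means that $\int e^{-|y|^2/(4\tau)}\,d\lambda(y)=Q$ for every $\tau>0$, which forces $\lambda=Q\,\delta_0$. We have proved the convergence of the measures in (T1). The convergence of the supports follows from it and from the lower bound in Proposition~\ref{p:mono}(c).
\end{proof}

\end{document}
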